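\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}{Question}

\title{Dictatorships are nearly extremal in every Cayley graph\\ generated by transpositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected weighted graph on $n$ vertices, and let $\Gamma$ be the Cayley graph on $S_n$ generated by the edges of $G$, viewed as transpositions. We prove that the Cheeger constants of $G$ and $\Gamma$ agree up to an absolute constant factor, and that so do their log-Sobolev constants. These are isoperimetric and entropic counterparts of Aldous' spectral gap conjecture, and they say that in both problems a dictatorship is nearly extremal.

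We also treat sets of all sizes. Given any set of permutations of measure $\mu\le 1/2$, some intersection of dictatorships of measure at most $\mu^{c}$ has edge-expansion at most $C$ times as large, where $c,C>0$ are absolute constants. The proof uses no representation theory; its main tool is the extension of Lipschitz maps from a random subset of a metric space.\\

\textbf{Keywords:} edge-isoperimetry, log-Sobolev inequality, interchange process, symmetric group.
\end{abstract}

\section{Introduction}
\subsection{Background}

A \emph{dictatorship} in $S_n$ is a set of permutations determined by the image or the preimage of a single point. Dictatorships have the least edge-boundary for their size in the Cayley graph generated by all the transpositions, as follows from the eigenvalue computation of Diaconis and Shahshahani \cite{DS}. Ellis, Filmus and Friedgut \cite{EFF2} proved a stability version of this for balanced sets, and asked which sets are extremal for other sizes. They record Ben Efraim's conjecture that the answer is always an initial segment of the lexicographic order. The basic such segments, the cosets of pointwise stabilizers, are intersections of dictatorships.

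A good deal has been learned since. The conjecture holds for sets of size $(n-t)!$ when $n$ is large \cite{EFF3}, and the stability theorem has been made sharp \cite{Filmus}. There is a theory of hypercontractivity on $S_n$ \cite{FKLM}, and Filmus and Minzer \cite{FM} indicate how to describe the sets whose boundary is $O(n\cdot n!)$. All this work relies on the symmetry of the full set of transpositions.

In this paper we ask whether dictatorships remain extremal when that symmetry is absent. Fix any weighted graph $G$ on $[n]$, place a different label on each vertex, and allow the two labels on an edge to be exchanged. This defines a Cayley graph $\Gamma$ on $S_n$, and the random walk on $\Gamma$ is the \emph{interchange process} on $G$. A single label performs the random walk on $G$, so a function of its position (a dictator function) behaves exactly like a function on $G$. The question is whether other functions can do much better.

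For the spectral gap they cannot. This was Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}: the graphs $G$ and $\Gamma$ have the same gap. However, the gap does not determine the isoperimetry. When $G$ is a path, the gap has order $n^{-2}$, whereas the best dictatorship has expansion of order $n^{-1}$ (see \cite{CDE} for a discussion of this case). Nor does it determine the log-Sobolev constant, which governs hypercontractivity.

For these two constants, the general methods lose unbounded factors. Comparison with the complete graph along paths \cite{DSC93}, combined with the Leighton--Rao theorem \cite{LR}, recovers the Cheeger constant up to a factor of $\log n$. The order of the log-Sobolev constant of $\Gamma$ is known when $G$ is complete \cite{DSC96,LY}. This can be transferred to other graphs by the comparison theorems of Alon and Kozma \cite{AK} and of Hermon and Salez \cite{HS}, but the transfer loses a factor of $\log n$ already for the hypercube. Bristiel and Caputo \cite{BC} study related entropy inequalities for permutations, and obtain sharp constants in the mean-field case. For $n$ \emph{independent} particles, such inequalities follow by tensorization (see e.g.\ \cite{CT,DSC96}). The difficulty with permutations is that moving one label always displaces another.

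We show that for both constants, and for every $G$, only an absolute factor is lost. As far as we know, neither statement was known. Our results are up to constants, and they do not settle Ben Efraim's exact conjecture. Their point is that they hold for every generating set of transpositions and all weights.

The rest of this section contains our notation, our results and an outline of the proof. In Section~\ref{sec:proof} we prove the main theorem, and in Section~\ref{sec:apps} we apply it to isoperimetry and to entropy.

\subsection{Notation}

Throughout, $n\ge2$, and $G$ is a connected graph on $[n]=\{1,\dots,n\}$ with weights $w(i,j)=w(j,i)\ge0$. We call $\pi(i)$ the \emph{label} in \emph{position} $i$. The graph $\Gamma$ has vertex-set $S_n$, and joins $\pi$ to $\pi\circ(i\,j)$ by an edge of weight $w(i,j)$.

For a nonempty set $S$ of vertices of either graph, $w(\partial S)$ is the total weight of the edges leaving $S$, and $\phi(S)=w(\partial S)/|S|$ is its \emph{expansion}. The \emph{Cheeger constants} $h(G)$ and $h(\Gamma)$ are the least expansions of sets containing at most half of the vertices. For $\cA\subset S_n$ we write $\mu(\cA)=|\cA|/n!$. The only dictatorships we need are those of the form $\{\pi:\pi^{-1}(a)\in S\}$. Such a set has measure $|S|/n$ and expansion $\phi(S)$.

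Given $p\in[1,2]$, the \emph{energies} of $g\colon[n]\to\RR$ and $F\colon S_n\to\RR$ are
\[
\cE_G(g)=\sum_{i<j}w(i,j)|g(i)-g(j)|^p,\qquad
\cE_\Gamma(F)=\frac12\sum_{i<j}w(i,j)\,\EE_\pi|F(\pi)-F(\pi\circ(i\,j))|^p ,
\]
where $\pi$ is uniform. If $F(\pi)=g(\pi^{-1}(1))$, then $\cE_\Gamma(F)=\cE_G(g)/n$. We write $\avg_U$ for the average over a set $U$. Taking $p=2$, the \emph{log-Sobolev constants} $\alpha(G)$ and $\alpha(\Gamma)$ are the largest numbers such that
\[
\cE_G(g)\ge\alpha(G)\sum_i g(i)^2\ln\frac{g(i)^2}{\avg_{[n]}g^2},\qquad
\cE_\Gamma(F)\ge\alpha(\Gamma)\,\Ent(F^2)
\]
for all nonzero $g$ and $F$, where $\Ent(f)=\EE[f\ln(f/\EE f)]$.

We write $\log$ for $\log_2$, and $x_+$ for $\max\{x,0\}$. The symbol $\ell_p$ denotes a finite-dimensional $\ell_p$ space, with norm $\|\cdot\|$. For $Z\colon[n]\to\ell_p$ with coordinates $Z_y$, we put
\[
\cE_G(Z)=\sum_y\cE_G(Z_y)=\sum_{i<j}w(i,j)\|Z(i)-Z(j)\|^p .
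\]
In inequalities, $c$ and $C$ denote positive absolute constants, which may change from line to line.

\subsection{Main results}

\begin{theorem}\label{thm:cheeger}
For every $G$, we have $c\,h(G)\le h(\Gamma)\le h(G)$.
\end{theorem}

Some loss is unavoidable here. If $G$ is the path on three vertices, then $\Gamma$ is a hexagon, so $h(G)=1$ and $h(\Gamma)=2/3$.

\begin{theorem}\label{thm:lsi}
For every $G$, we have $c\,\alpha(G)\le\alpha(\Gamma)\le\alpha(G)$.
\end{theorem}

Our third theorem concerns sets of all sizes.

\begin{theorem}\label{thm:profile}
Let $\cA\subset S_n$ have measure $\mu\in(0,1/2]$. Then
\begin{equation}\label{eq:profile}
\phi(\cA)\ge c\min_{0<|S|\le n/2}\ \phi(S)\max\Bigl\{1,\frac{\log(1/\mu)}{\log(n/|S|)}\Bigr\}.
\end{equation}
Moreover, there is a nonempty intersection of dictatorships $\cB$ with
\[
\phi(\cB)\le C\phi(\cA)\qquad\text{and}\qquad\mu(\cB)\le\min\{1/2,\mu^c\}.
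\]
If $\mu\ge1/n$, then one may also require that $\mu(\cB)\le\mu$.
\end{theorem}

All three theorems come from a single inequality, which transfers a Faber--Krahn inequality from $G$ to $\Gamma$. It involves a potential $V$, which is needed only for constructing $\cB$; the reader may take $V=0$ at first.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0\in(0,1]$ with the following property. Let $p\in[1,2]$, let $m$ be a positive integer, let $\kappa>0$, and let $V\colon[n]\to[0,\infty)$. Put $\omega(z)=\min\{m,\log z\}$ and $|V|=\sum_uV(u)$. Suppose that
\begin{equation}\label{eq:hyp}
\cE_G(g)+\sum_uV(u)g(u)^p\ \ge\ \kappa\,\omega\Bigl(\frac{n}{|\supp g|}\Bigr)\sum_ug(u)^p
\end{equation}
for every $g\colon[n]\to[0,\infty)$ with $0<|\supp g|\le n/2$. Then
\[
\cE_\Gamma(F)+|V|\ge c_0\kappa m
\]
for every $F\colon S_n\to[0,\infty)$ with $\EE F^p=1$ and $\mu(\supp F)\le2^{-m}$.
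\end{theorem}

\subsection{Proof overview}

The function $F$ determines a metric $D$ on the positions, in which $i$ and $j$ are close if $F$ is insensitive to exchanging their labels. Up to a constant, $\cE_\Gamma(F)$ is the sum of $w(i,j)D(i,j)^p$. So a map on $[n]$ which is Lipschitz for $D$ has small energy on $G$, and by \eqref{eq:hyp} it cannot be very spread out. Our task is to find Lipschitz maps which are spread out.

\subsubsection*{Part 1 (Sections~\ref{sec:spread}--\ref{sec:reveal})}
Draw $\pi$ with density $F^p$, and reveal all the labels outside a set $H$ of positions. Each $u\in H$ then has a conditional law for its own label, and these laws give a $1$-Lipschitz map $Z^H\colon H\to\ell_p$. Since $F$ has small support, revealing the positions one by one must yield a lot of information. It follows that the spreads of the maps $Z^H$, for random $H$ of sizes $s=2,\dots,n$, add up to at least $cm$. This step is a version of the martingale method of Lu and Yau \cite{LuYau}.

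\subsubsection*{Part 2 (Sections~\ref{sec:extend}--\ref{sec:culmination})}
The map $Z^H$ is defined only on $H$, whereas \eqref{eq:hyp} concerns functions on all of $[n]$. We therefore extend it, using a Whitney-type partition of unity in the manner of Johnson, Lindenstrauss and Schechtman \cite{JLS} and of Lee and Naor \cite{LN}. For a general subset of a metric space, such an extension has an unbounded cost. But a random set of size $s$ typically meets the $n/s$ nearest neighbours of any given point, and this allows us to extend at a cost of only $(n/s)^{1/2}$ in energy. The average of $(n/s)^{1/2}$ over $s\le n$ is bounded, which is why we lose only a constant.

There is one complication. The map $Z^H$ depends on $H$, so its extension might be spread out on $H$ and nowhere else. We deal with this by extending from a part of $H$, and evaluating on the rest of $H$, which is then a fresh random sample.

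\section{Proof of the main theorem}\label{sec:proof}

Throughout this section we fix $p,m,\kappa,V$ satisfying \eqref{eq:hyp}, and a function $F\ge0$ with $\EE F^p=1$. The assumption on $\supp F$ is used only in Lemma~\ref{lem:reveal}. We often use the inequality $|a+b|^p\le2|a|^p+2|b|^p$, and the bound
\begin{equation}\label{eq:omega}
\omega(z')\le\omega(z)+(\log(z'/z))_+ .
\end{equation}

\subsection{Measuring spread}\label{sec:spread}

Let $U\subset[n]$ be nonempty. For $h\colon U\to[0,\infty)$ and $0<\delta\le1$, define
\[
T_U^\delta(h)=\min_{b\ge0}\Bigl(\delta b+\avg_U\,(h-b)_+\Bigr),\qquad N_U(h)=\sum_{k=0}^mT_U^{2^{-k}}(h).
\]
Thus $T_U^\delta(h)$ is the contribution to the mean of $h$ from its largest $\delta$-fraction of values. The functional $T_U^\delta$ is monotone, subadditive and positively homogeneous, and hence so is $N_U$. We have $T_U^1(h)=\avg_Uh$, and
\begin{equation}\label{eq:top}
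\avg_U\,(h\one_W)\le T_U^\delta(h)\le\min\{\avg_Uh,\ \delta\max_U h\}\qquad\text{whenever }|W|\le\delta|U| .
\end{equation}
Summing over $k$, and using $\max_U h\le|U|\avg_Uh$, gives
\begin{equation}\label{eq:N}
N_U(1)\le2,\qquad\avg_Uh\le N_U(h)\le(\omega(|U|)+3)\avg_Uh .
\end{equation}
The \emph{spread} on $U$ of a real function $g$, and of a map $Z$ into $\ell_p$, are
\[
J_U(g)=\min_{t\in\RR}N_U(|g-t|^p),\qquad J_U(Z)=\sum_yJ_U(Z_y).
\]
Given a map $y\mapsto y'$ between two index sets, the associated \emph{merging map} between $\ell_p$ spaces is $(Pz)_{y'}=(\sum_{y\mapsto y'}|z_y|^p)^{1/p}$. It is $1$-Lipschitz, by the triangle inequality in each group of coordinates.

\begin{lemma}\label{lem:spread}
Let $Z,Z'\colon U\to\ell_p$.
\begin{enumerate}[(a)]
\item If $W\subset U$ is nonempty, then $J_W(Z)\le\frac{|U|}{|W|}J_U(Z)$. If $W$ is a uniform random subset of $U$ of a given size, then $\EE J_W(Z)\le J_U(Z)$.
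\item If $U=U_1\cup U_2$ and $|U_1\cap U_2|\ge|U|/3$, then $J_U(Z)\le C(J_{U_1}(Z)+J_{U_2}(Z))$.
\item $J_U(Z)\le2J_U(Z')+2(\omega(|U|)+3)\avg_U\|Z-Z'\|^p$.
\item $J_U(PZ)\le J_U(Z)$ for every merging map $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use on $W$ the values of $t$ and $b$ which are optimal for $U$.

For (b), consider one coordinate $g$. Let $J_i=J_{U_i}(g)$, attained at $t_i$. Averaging over $U_1\cap U_2$ gives $|t_1-t_2|^p\le6(J_1+J_2)$. On $U$ we have
\[
|g-t_1|^p\le|g-t_1|^p\one_{U_1}+2|g-t_2|^p\one_{U_2}+2|t_1-t_2|^p .
\]
Now apply $N_U$, noting that $N_U(h\one_{U_i})\le N_{U_i}(h)$.

Part (c) follows from subadditivity and \eqref{eq:N}. For (d), let $t=(t_y)$ be the optimal constants for $Z$. Then $|(PZ)_{y'}-(Pt)_{y'}|^p\le\sum_{y\mapsto y'}|Z_y-t_y|^p$, and subadditivity applies again.
\end{proof}

The hypothesis \eqref{eq:hyp} bounds the spread of a map in terms of its energy. The proof is the slicing argument of Bakry, Coulhon, Ledoux and Saloff-Coste \cite{BCLS}.

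\begin{lemma}\label{lem:sobolev}
If $Z\colon[n]\to\ell_p$ satisfies $\|Z(u)\|\le1$ for all $u$, then $\kappa n\,J_{[n]}(Z)\le C(\cE_G(Z)+|V|)$.
\end{lemma}

\begin{proof}
Write $Q(g)$ for the left-hand side of \eqref{eq:hyp}. We first show that
\begin{equation}\label{eq:slice}
\kappa n\,N_{[n]}(g^p)\le CQ(g)\qquad\text{if }g\ge0\text{ and }|\supp g|\le n/2 .
\end{equation}
For $j\in\mathbb Z$, let $W_j=\{g>2^j\}$ and $g_j=\min\{(g-2^j)_+,2^j\}$. Put $\omega_j=\omega(n/|W_j|)\ge1$ and $a_j=|W_j|\omega_j$, with $\omega_j=m$ if $W_j$ is empty. The $g_j$ are nondecreasing functions of $g$ which sum to $g$, so $\sum_jQ(g_j)\le Q(g)$. Also, $g_j$ is supported on $W_j$ and equals $2^j$ on $W_{j+1}$. Hence \eqref{eq:hyp} gives
\[
\kappa\sum_j2^{jp}|W_{j+1}|\omega_j\le Q(g).
\]
For $0<z\le1$ we have $z\log(1/z)\le6z+1/8$. Taking $z=|W_{j+1}|/|W_j|$ and using \eqref{eq:omega}, we obtain $a_{j+1}\le7|W_{j+1}|\omega_j+a_j/8$. So the finite quantity $A=\sum_j2^{jp}a_j$ satisfies $A\le28Q(g)/\kappa+A/2$. Finally, $g^p\le\sum_j2^{(j+1)p}\one_{W_j}$, and $nN_{[n]}(\one_{W_j})\le4a_j$ by \eqref{eq:top}. This proves \eqref{eq:slice}.

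Now let $t_y$ be a median of $Z_y$, and apply \eqref{eq:slice} to the positive and negative parts of $Z_y-t_y$. Summing over $y$,
\[
\kappa n\,J_{[n]}(Z)\le C\Bigl(\cE_G(Z)+\sum_uV(u)\|Z(u)-t\|^p\Bigr).
\]
Since $|t_y|^p\le2\avg_{[n]}|Z_y|^p$, we have $\|t\|^p\le2$, and the lemma follows.
\end{proof}

\subsection{A metric on the positions}\label{sec:metric}

For $\sigma\in S_n$, let $d(\sigma)=(\EE_\pi|F(\pi)-F(\pi\circ\sigma)|^p)^{1/p}$, and write $d(i,j)$ when $\sigma=(i\,j)$. Clearly $d(\sigma)\le2$ and $d(\sigma\circ\tau)\le d(\sigma)+d(\tau)$. Let $D_0$ be the shortest-path distance on $[n]$ for the edge-lengths $d(i,j)$.

Given a simple path from $i$ to $j$, we can write $(i\,j)$ as a product of the transpositions along the path, each used at most twice. Hence $D_0\le d\le2D_0$. Fix $0<\epsilon\le1$, and put $D(i,j)=2D_0(i,j)+\epsilon$ for $i\ne j$, and $D(i,i)=0$. Then $D$ is a metric, and $d\le D\le2d+\epsilon\le5$. The word `Lipschitz' will always refer to $D$. Define
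\begin{equation}\label{eq:Y}
Y=\frac1{\kappa n}\Bigl(\sum_{i<j}w(i,j)D(i,j)^p+|V|\Bigr),\qquad\text{so that}\qquad
\lim_{\epsilon\to0}\kappa nY\le8\cE_\Gamma(F)+|V| .
\end{equation}

Let $\nu$ be the probability measure on $S_n$ with density $F^p$. Let $H\subset[n]$ and $u\in H$. Consider the pairs $y=(\xi,a)$, where $\xi\colon[n]\setminus H\to[n]$ is an injection and $a\in[n]$, and define
\[
q^H_u(y)=\nu\{\pi:\ \pi|_{[n]\setminus H}=\xi,\ \pi(u)=a\},\qquad Z^H_y(u)=q^H_u(y)^{1/p}.
\]
Thus $Z^H$ maps $H$ into the unit sphere of an $\ell_p$ space.

\begin{lemma}\label{lem:Z}
The map $Z^H$ is $1$-Lipschitz. If $X\subset H$, then there is a merging map $P$ such that $PZ^X(u)=Z^H(u)$ for all $u\in X$.
\end{lemma}

\begin{proof}
Let $u,v\in H$, and let $\Omega_y$ be the event in the definition of $q_u^H(y)$. Composition with $(u\,v)$ carries $\Omega_y$ to the corresponding event for $v$. So $Z^H_y(u)$ and $Z^H_y(v)$ are the $L^p$ norms of $F(\pi)\one_{\Omega_y}(\pi)$ and $F(\pi\circ(u\,v))\one_{\Omega_y}(\pi)$ respectively. The $\Omega_y$ partition $S_n$, so the triangle inequality gives $\|Z^H(u)-Z^H(v)\|\le d(u,v)$.

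For the second statement, merge along the map which forgets the values of $\xi$ on $H\setminus X$.
\end{proof}

We write $J_s$ for the expectation of $J_H(Z^H)$, where $H$ is a uniform random $s$-subset of $[n]$. Note that $J_1=0$.

\subsection{Revealing the positions}\label{sec:reveal}

Put $\lambda=1/(2m)$, and for $a,b\ge0$ let
\[
\Delta(a,b)=(1-\lambda)a+\lambda b-a^{1-\lambda}b^\lambda\ \ge0 .
\]
Let $\bar q^H=\avg_{u\in H}q_u^H$, and let $I_s$ be the expectation of $\avg_{u\in H}\sum_y\Delta(q^H_u(y),\bar q^H(y))$ for a uniform random $s$-subset $H$.

\begin{lemma}\label{lem:info}
For every $s$, we have $I_s\le C\lambda J_s$.
\end{lemma}

\begin{proof}
It suffices to show that $\avg_H\Delta(g^p,\avg_Hg^p)\le C\lambda J_H(g)$ for every $g\ge0$. By homogeneity we may assume that $\avg_Hg^p=1$. Let $J_H(g)$ be attained at $t$; we may take $t\ge0$. The triangle inequality in $L^p(H)$ gives $|1-t|^p\le\avg_H|g-t|^p\le J_H(g)$. So the function $h=|g-1|^p$ satisfies $N_H(h)\le6J_H(g)$, by \eqref{eq:N}.

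Write $a=g^p$. Since $1-a^{-\lambda}\le\lambda\ln a$, we have
\[
\Delta(a,1)\le\lambda(a\ln a-a+1)\le\lambda(a-1)^2 .
\]
Where $a\le4$, we have $|a-1|\le5|g-1|$ and $|g-1|\le3$, so $\Delta(a,1)\le75\lambda h$. Where $a>4$, we have $g>2$, so $a\le4h$. There we also have $\Delta(a,1)\le a$, and so
\[
\Delta(a,1)\le a\min\{1,\lambda\ln a\}\le2\lambda a\,\omega(a)\le8\lambda h\sum_{k=0}^m\one_{\{a\ge2^k\}} .
\]
By Markov's inequality, the set $\{a\ge2^k\}$ has density at most $2^{-k}$ in $H$. Now \eqref{eq:top} gives $\avg_H\Delta(a,1)\le83\lambda N_H(h)$.
\end{proof}

Fix an ordering $i_1,\dots,i_n$ of the positions, and let
\[
f_t=\EE[F^p\mid\pi(i_1),\dots,\pi(i_t)],
\]
so that $f_0=1$ and $f_n=F^p$. Let $H=\{i_t,\dots,i_n\}$ and $u=i_t$. Then $\bar q^H$ is the law obtained by drawing $\xi$ according to $\nu$, and then drawing $a$ uniformly from the labels not used by $\xi$. Therefore, $\nu$-almost surely,
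\begin{equation}\label{eq:ratio}
\frac{f_t}{f_{t-1}}=\frac{q^H_u(y)}{\bar q^H(y)},\qquad\text{where }y=(\pi|_{[n]\setminus H},\pi(u)).
\end{equation}
If the ordering is uniformly random, then $H$ is a uniform set of size $n-t+1$, and $u$ is uniform in $H$.

\begin{lemma}\label{lem:reveal}
If $\mu(\supp F)\le2^{-m}$, then $\sum_sI_s\ge1/50$.
\end{lemma}

\begin{proof}
Fix an ordering, and work under $\nu$. Let $M_t=f_t^{-\lambda}$. By \eqref{eq:ratio},
\[
\EE_\nu[M_t\mid\pi(i_1),\dots,\pi(i_{t-1})]=M_{t-1}(1-A_t),
\]
where $A_t\ge0$ and $\EE_\nu A_t=\sum_y\Delta(q_u^H(y),\bar q^H(y))$. Since $2\lambda\le1$, H\"older's inequality and \eqref{eq:ratio} show that $M_t^2$ is a supermartingale too.

Let $\tau$ be the first $t$ with $M_t>7$, or $\tau=n$ if there is none. On the one hand,
\[
\EE_\nu M_\tau=1-\sum_t\EE_\nu[\one_{\{\tau\ge t\}}M_{t-1}A_t]\ge1-7\sum_t\EE_\nu A_t .
\]
On the other hand, $M_\tau\le M_n+M_\tau^2/7$ and $\EE_\nu M_\tau^2\le1$, while
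\[
\EE_\nu M_n=\EE F^{p(1-\lambda)}\le\mu(\supp F)^\lambda\le2^{-1/2}.
\]
Hence $7\sum_t\EE_\nu A_t\ge1-2^{-1/2}-1/7>7/50$. Now average over the ordering.
\end{proof}

\subsection{Extending Lipschitz maps}\label{sec:extend}

Let $\rho\colon[n]\to[0,\infty)$ be a $1$-Lipschitz function, which we think of as a local scale. Define
\[
\beta(u)=|\{v:D(u,v)<\rho(u)\}|,\qquad\beta(u,v)=1+\beta(u)+\beta(v).
\]

\begin{lemma}\label{lem:extend}
\begin{enumerate}[(a)]
\item There is a map $L\colon[n]\to\ell_p$, with nonnegative coordinates $(L_z)_{z\in[n]}$, such that $\|L(u)\|=\rho(u)$, $|\supp L_z|\le\beta(z)$, and
\[
\|L(u)-L(v)\|^p\le C\beta(u,v)^{1/2}D(u,v)^p .
\]
\item Suppose that $\rho(u)=D(u,X)$ for a nonempty set $X\subset[n]$, and let $x(u)$ be a point of $X$ nearest to $u$. Let $Z\colon X\to\ell_p$ be $1$-Lipschitz. Then there is a map $\bar Z$ from $[n]$ to the convex hull of $Z(X)$ such that $\|\bar Z(u)-Z(x(u))\|\le3\rho(u)$ and
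\[
\|\bar Z(u)-\bar Z(v)\|^p\le C\beta(u,v)^{1/2}D(u,v)^p .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in[n]$, define the bump function $B_z(u)=(1-4D(u,z)/\rho(z))_+^2$, with $B_z=0$ if $\rho(z)=0$. If $B_z(u)>0$, then $D(u,z)<\rho(z)/4$, and so
\begin{equation}\label{eq:bump}
\tfrac34\rho(z)<\rho(u)<\tfrac54\rho(z),\qquad D(u,z)<\tfrac13\rho(u).
\end{equation}
Thus $|\supp B_z|\le\beta(z)$, and the vector $B(u)=(B_z(u))_z$ has at most $\beta(u)$ nonzero entries. If $\rho(u)>0$, then $\|B(u)\|\ge B_u(u)=1$, and we put $\Theta(u)=B(u)/\|B(u)\|$.

Consider distinct $u,v$ with $\rho(u)\ge\rho(v)$. Call them \emph{near} if $D(u,v)\le\rho(u)/2$, and \emph{far} otherwise. We claim that if they are near, then
\begin{equation}\label{eq:theta}
\rho(u)\|\Theta(u)-\Theta(v)\|\le40\,\beta(u,v)^{1/(2p)}D(u,v).
\end{equation}
Indeed, in this case $\rho(v)\ge\rho(u)/2>0$. By \eqref{eq:bump}, every $z$ with $B_z(u)+B_z(v)>0$ has $\rho(z)>\frac25\rho(u)$, and therefore
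\[
|B_z(u)-B_z(v)|\le\frac{10D(u,v)}{\rho(u)}\Bigl(\sqrt{B_z(u)}+\sqrt{B_z(v)}\Bigr).
\]
By Cauchy--Schwarz, $\sum_zB_z(u)^{p/2}\le\beta(u)^{1/2}\|B(u)\|^{p/2}\le\beta(u)^{1/2}\|B(u)\|^p$, and likewise for $v$. Hence
\[
\|B(u)-B(v)\|\le\frac{20D(u,v)}{\rho(u)}\,\beta(u,v)^{1/(2p)}\max\{\|B(u)\|,\|B(v)\|\}.
\]
Normalizing two vectors multiplies their distance by at most $2$ divided by the larger of their norms. This proves \eqref{eq:theta}.

For (a), let $L(u)=\rho(u)\Theta(u)$, with $L(u)=0$ if $\rho(u)=0$. For a far pair, $\|L(u)-L(v)\|\le2\rho(u)\le4D(u,v)$. For a near pair, use \eqref{eq:theta} and $|\rho(u)-\rho(v)|\le D(u,v)$.

For (b), let $\bar Z=Z$ on $X$, and for $u\notin X$ let
\[
\bar Z(u)=\sum_z\Theta_z(u)^p\,Z(x(z)).
\]
The coefficients sum to $1$. If $B_z(u)>0$, then \eqref{eq:bump} gives $D(x(z),u)\le\frac53\rho(u)$. So $\|\bar Z(u)-Z(x(u))\|\le3\rho(u)$, as required. For a far pair, it follows that
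\[
\|\bar Z(u)-\bar Z(v)\|\le6\rho(u)+D(x(u),x(v))\le8\rho(u)+D(u,v)\le17D(u,v).
\]
For a near pair, write
\[
\bar Z(u)-\bar Z(v)=\sum_z\bigl(\Theta_z(u)^p-\Theta_z(v)^p\bigr)\bigl(Z(x(z))-Z(x(u))\bigr).
\]
Each $z$ which contributes has $D(x(z),x(u))\le4\rho(u)$. By H\"older's inequality,
\[
\sum_z|\Theta_z(u)^p-\Theta_z(v)^p|\le p\,\|\Theta(u)+\Theta(v)\|^{p-1}\|\Theta(u)-\Theta(v)\|\le4\|\Theta(u)-\Theta(v)\| .
\]
So \eqref{eq:theta} completes the proof.
\end{proof}

\subsection{The distance to a random set}\label{sec:random}

For each $u$, list the points of $[n]$ in order of distance from $u$, breaking ties in a fixed way. Let their distances from $u$ be $0=\sigma_0(u)\le\dots\le\sigma_{n-1}(u)$. Each $\sigma_j$ is an order statistic of $1$-Lipschitz functions, so it is $1$-Lipschitz. Let $R_j=\avg_{[n]}\sigma_j^p$.

\begin{lemma}\label{lem:neighbours}
For $1\le j\le n/2$, we have $\omega(n/j)R_j\le Cj^{1/2}Y$. Furthermore,
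\begin{equation}\label{eq:average}
\frac1n\sum_{j=0}^{n-1}R_j=\avg_{u,v\in[n]}D(u,v)^p\le Cn^{1/2}Y .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:extend}(a) with $\rho=\sigma_j$, for which $\beta(u)\le j$ for all $u$. Each $L_z$ is supported on at most $j$ points, so we may apply \eqref{eq:hyp} to it. Summing over $z$, and recalling that $\sigma_j\le5$, gives
\[
\kappa\,\omega(n/j)\,nR_j\le\cE_G(L)+25|V|\le Cj^{1/2}\kappa nY .
\]

Now take $j=\lfloor n/2\rfloor$, and choose $u_0$ with $\sigma_j(u_0)^p\le R_j\le Cn^{1/2}Y$. The function $g(u)=(D(u,u_0)-\sigma_j(u_0))_+$ is $1$-Lipschitz, is at most $5$, and is supported on at most $n/2$ points. So \eqref{eq:hyp} gives $\avg_{[n]}g^p\le25Y$. Hence $\avg_uD(u,u_0)^p\le Cn^{1/2}Y$, and \eqref{eq:average} follows from the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:random}
Let $X$ be a uniform random $r$-subset of $[n]$, where $r\ge1$, and let $\rho(u)=D(u,X)$. Then $\EE\beta(u)\le n/r$ for every $u$, and
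\[
(\omega(5r)+3)\,\EE\avg_{[n]}\rho^p\le C(n/r)^{1/2}Y .
\]
\end{lemma}

\begin{proof}
Let $K$ be the number of points which precede the first point of $X$ in the list for $u$. Then $\rho(u)=\sigma_K(u)$ and $\beta(u)\le K$. The law of $K$ does not depend on $u$, so
\[
\EE\avg_{[n]}\rho^p=\sum_{j\ge1}\Pr[K=j]\,R_j .
\]
Since $\Pr[K\ge j]\le(1-r/n)^j$, we have $\EE K\le n/r$ and $\EE K^2\le2(n/r)^2$.

For $j\le n/2$, \eqref{eq:omega} gives $\omega(5r)+3\le\omega(n/j)(4+5rj/n)$. By Lemma~\ref{lem:neighbours}, these $j$ contribute at most
\[
CY\,\EE\bigl[K^{1/2}(4+5rK/n)\bigr]\le C(n/r)^{1/2}Y
\]
to the quantity to be bounded. For $j>n/2$, we have
\[
\Pr[K=j]=\frac rn\binom{n-1-j}{r-1}\Big/\binom{n-1}{r-1}\le\frac rn\,2^{1-r}.
\]
By \eqref{eq:average}, these $j$ contribute at most $C(\log(5r)+3)\,r2^{-r}n^{1/2}Y\le C(n/r)^{1/2}Y$.
\end{proof}

\subsection{Culmination of the proof}\label{sec:culmination}

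\begin{proposition}\label{prop:key}
For every $s\le n$, we have
\[
J_s\le\frac{C}{\sqrt{ns}}\cdot\frac{\cE_\Gamma(F)+|V|}{\kappa}.
\]
\end{proposition}

\begin{proof}
As $J_s$ does not depend on $\epsilon$, by \eqref{eq:Y} it is enough to prove that $J_s\le C(n/s)^{1/2}Y$.

If $H=\{u,v\}$, then $J_H(Z^H)\le CD(u,v)^p$, by \eqref{eq:N} and Lemma~\ref{lem:Z}. So the case $s=2$ follows from \eqref{eq:average}.

Suppose that $s\ge3$, and let $r=\lfloor s/3\rfloor$, so that $s\le5r$. Choose two disjoint random $r$-subsets of the random set $H$, and apply Lemma~\ref{lem:spread}(b) to their complements in $H$. This gives
\begin{equation}\label{eq:split}
J_s\le C\,\EE J_U(Z^H),
\end{equation}
where $X$ is a uniform $r$-subset of $[n]$, $U$ is a uniform $(s-r)$-subset of $[n]\setminus X$, and $H=X\cup U$.

Let $\rho(u)=D(u,X)$, and let $\bar Z$ be the extension of $Z^X$ given by Lemma~\ref{lem:extend}(b). The important point is that $\bar Z$ and $\rho$ depend only on $X$, and not on $U$. Let $P$ be the merging map from Lemma~\ref{lem:Z}. For $u\in U$, we have
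\[
\|Z^H(u)-P\bar Z(u)\|\le\|Z^H(u)-Z^H(x(u))\|+\|PZ^X(x(u))-P\bar Z(u)\|\le4\rho(u).
\]
So parts (c) and (d) of Lemma~\ref{lem:spread} give
\[
J_U(Z^H)\le2J_U(\bar Z)+32(\omega(5r)+3)\avg_U\rho^p .
\]
We now average over $U$, keeping $X$ fixed. As $|[n]\setminus X|\ge2n/3$, Lemma~\ref{lem:spread}(a) yields
\[
\EE_UJ_U(Z^H)\le3J_{[n]}(\bar Z)+48(\omega(5r)+3)\avg_{[n]}\rho^p .
\]

It remains to average over $X$. The second term contributes at most $C(n/r)^{1/2}Y$, by Lemma~\ref{lem:random}. For the first term, note that $\|\bar Z(u)\|\le1$ for all $u$. So Lemmas~\ref{lem:sobolev}, \ref{lem:extend}(b) and \ref{lem:random} give
\[
\EE J_{[n]}(\bar Z)\le\frac C{\kappa n}\Bigl(\sum_{i<j}w(i,j)D(i,j)^p\,\EE\bigl[\beta(i,j)^{1/2}\bigr]+|V|\Bigr)\le C(n/r)^{1/2}Y .
\]
Together with \eqref{eq:split}, this proves the proposition.
\end{proof}

Since $\sum_{s\le n}(ns)^{-1/2}\le2$, Lemma~\ref{lem:info} and Proposition~\ref{prop:key} imply that
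\begin{equation}\label{eq:total}
\frac1\lambda\sum_sI_s\le C\,\frac{\cE_\Gamma(F)+|V|}{\kappa}.
\end{equation}
If $\mu(\supp F)\le2^{-m}$, then the left-hand side is at least $m/25$, by Lemma~\ref{lem:reveal}. This proves Theorem~\ref{thm:main}.\qed

\section{Isoperimetric and log-Sobolev inequalities}\label{sec:apps}

\subsection{Entropy}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
The functions $F(\pi)=g(\pi^{-1}(1))$ show that $\alpha(\Gamma)\le\alpha(G)$.

For the lower bound, let $p=2$ and $V=0$. By Jensen's inequality, the definition of $\alpha(G)$ gives $\cE_G(g)\ge\alpha(G)\ln(n/|\supp g|)\sum_ug(u)^2$. So \eqref{eq:hyp} holds with $\kappa=\alpha(G)\ln2$, for every $m$.

Let $\EE F^2=1$. Replacing $F$ by $|F|$ does not increase its energy, so we may assume that $F\ge0$. The bound \eqref{eq:total} makes no assumption on $\supp F$, and we let $m\to\infty$ in it. Then $\lambda\to0$, and $\Delta(a,b)/\lambda\to a\ln(a/b)-a+b$. By \eqref{eq:ratio}, the left-hand side of \eqref{eq:total} tends to the average over orderings of
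\[
\sum_t\EE_\nu\ln\frac{f_t}{f_{t-1}}=\EE_\nu\ln F^2=\Ent(F^2).
\]
Hence $\alpha(G)\Ent(F^2)\le C\cE_\Gamma(F)$.
\end{proof}

The standard consequences of a log-Sobolev inequality \cite{DSC96} now hold for the interchange process, with the constant of a single particle. It is hypercontractive at rate $c\,\alpha(G)$, and its $L^2$ mixing time is $O(\alpha(G)^{-1}\log n)$. The lower bound $c\,\alpha(G)$ also passes to every process obtained by identifying labels, such as the exclusion process with any number of particles and colours.

\subsection{Edge-expansion}

In this subsection $p=1$. If $F=\one_\cA/\mu(\cA)$, then $\EE F=1$ and $\cE_\Gamma(F)=\phi(\cA)$. Call $S\subset[n]$ \emph{small} if $0<|S|\le n/2$, and put $\gamma(S)=|S|\,\omega(n/|S|)$. By integrating over the level sets of $g$, we see that \eqref{eq:hyp} holds provided that
\begin{equation}\label{eq:sets}
w(\partial S)+\sum_{u\in S}V(u)\ge\kappa\gamma(S)\qquad\text{for all small }S .
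\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cheeger}]
Dictatorships give the upper bound. For the lower bound, \eqref{eq:sets} holds with $m=1$, $V=0$ and $\kappa=h(G)$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Let $m=\lfloor\log(1/\mu)\rfloor$, so that $m\ge\frac12\log(1/\mu)$. To obtain \eqref{eq:profile}, apply Theorem~\ref{thm:main} with $V=0$ and $\kappa=\min_S\phi(S)/\omega(n/|S|)$, the minimum being over small sets.

The set $\cB$ will have the form $\{\pi:\pi^{-1}(a)\in S_a\text{ for }a=1,\dots,t\}$. Here any two of the small sets $S_a$ are equal or disjoint, and each set $S$ occurs at most $|S|$ times. Such a set $\cB$ is nonempty, and has measure at most $1/2$. For a uniform $\pi\in\cB$, the position of label $a$ is uniform in $S_a$, and an edge leaves $\cB$ only if it moves some label $a$ out of $S_a$. Therefore,
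\begin{equation}\label{eq:B}
\phi(\cB)\le\sum_{a=1}^t\phi(S_a),\qquad\mu(\cB)\le\prod_{a=1}^t\frac{|S_a|}{n-t+1}.
\end{equation}

Suppose first that $\mu\ge1/n$. Let $S$ attain the minimum in \eqref{eq:profile}, and let $t=\lceil\log(1/\mu)/\log(n/|S|)\rceil$. Since $(n/|S|)^{|S|}\ge(n/|S|)2^{|S|-1}\ge n$, we have $t\le|S|$. Take $S_1=\dots=S_t=S$. Then $\mu(\cB)\le(|S|/n)^t\le\mu$, and $\phi(\cB)\le t\phi(S)\le C\phi(\cA)$.

In general, we find the sets $S_a$ in three steps.

\medskip\noindent\textbf{Step 1: a fractional packing.}
Let $\kappa=2\phi(\cA)/(c_0m)$. By Theorem~\ref{thm:main}, every $V\ge0$ satisfying \eqref{eq:sets} has $|V|\ge c_0\kappa m-\phi(\cA)=c_0\kappa m/2$. By linear programming duality, there are weights $z_S\ge0$ on the small sets, such that $\sum_{S\ni u}z_S\le1$ for each $u$, and
\[
\sum_Sz_S\bigl(\kappa\gamma(S)-w(\partial S)\bigr)\ge c_0\kappa m/2 .
\]
So $\Lambda=\sum_Sz_S\gamma(S)$ satisfies $\Lambda\ge c_0m/2$ and $\sum_Sz_Sw(\partial S)\le\kappa\Lambda$.

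\medskip\noindent\textbf{Step 2: disjoint sets.}
Select each $S$ independently with probability $z_S/4$. From each selected set, delete the points which lie in another selected set. Call the nonempty sets which remain \emph{pieces}; they are small and disjoint.

Given that $S$ is selected, each of its points survives with probability at least $3/4$. So the sum $\Lambda'$ of $\gamma$ over the pieces has mean at least $3\Lambda/16$. An edge which leaves a piece must leave a selected set, and it leaves at most two pieces. So the sum $W$ of the boundary weights of the pieces has mean at most $\kappa\Lambda/2$. Hence some outcome has $\Lambda'-W/(4\kappa)\ge\Lambda/16$. For this outcome, $\Lambda'\ge c_0m/32$ and $W\le4\kappa\Lambda'$.

\medskip\noindent\textbf{Step 3: choosing the labels.}
Give each piece $S$ exactly $|S|$ tokens, each with \emph{value} $\omega(n/|S|)\in[1,m]$ and \emph{cost} $\phi(S)$. The total value is $\Lambda'$, and the total cost is $W$. Take tokens in increasing order of the ratio of cost to value, until their value reaches $c_0m/32$. Their value is then at most $2m$, so their cost is at most $8\kappa m\le C\phi(\cA)$.

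We have taken at most $n$ tokens. If necessary, keep only the $\max\{1,\lfloor n/4\rfloor\}$ most valuable; this retains at least an eighth of the value. Let $S_1,\dots,S_t$ be the pieces of the remaining tokens. Then $n-t+1\ge3n/4$, and \eqref{eq:B} gives $\phi(\cB)\le C\phi(\cA)$ and
\[
\log\frac1{\mu(\cB)}\ge\sum_a\log\frac{3n}{4|S_a|}\ge\frac12\sum_a\log\frac n{|S_a|}\ge\frac{c_0m}{512}.\qedhere
\]
\end{proof}

Here are two examples, with unit weights.
\begin{itemize}
\item If $G$ is a path, then $\Gamma$ is the permutahedron, and \eqref{eq:profile} gives $\phi(\cA)\ge c\log(1/\mu)/n$. This is sharp for $\mu\ge2^{-\lfloor n/2\rfloor}$, as one sees by confining $\lceil\log(1/\mu)\rceil$ labels to half of the path.
\item If $G$ is a hypercube, then $\phi(S)\ge\log(n/|S|)$ by Harper's inequality \cite{Harper}, so $\phi(\cA)\ge c\log(1/\mu)$ for all $\cA$. Also, $\alpha(G)$ has order $1$ \cite{DSC96}, and hence so does $\alpha(\Gamma)$.
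\end{itemize}

The proof also says something about the structure of nearly extremal sets. Whatever the graph $G$, they are stable when a small random set of positions is reshuffled.

\begin{corollary}\label{cor:stable}
Let $\pi$ be uniform in a nonempty set $\cA\subset S_n$. Obtain $\pi'$ from $\pi$ by choosing $s$ positions uniformly at random, and permuting their labels uniformly at random. Then
\[
\Pr[\pi'\notin\cA]\le C\sqrt{\frac sn}\cdot\frac{\phi(\cA)}{h(G)} .
\]
\end{corollary}

\begin{proof}
Let $p=m=1$, $V=0$, $\kappa=h(G)$ and $F=\one_\cA/\mu$, where $\mu=\mu(\cA)$. Take a random ordering of the positions, and let the last $s$ be the chosen ones. The martingale $\mu f_t$ takes values in $[0,1]$ and ends at $\one_\cA$, so
\[
\mu\Pr[\pi'\notin\cA]=\EE(\mu f_n-\mu f_{n-s})^2\le\mu\sum_{t>n-s}\EE|f_t-f_{t-1}| .
\]
By \eqref{eq:ratio}, $\EE|f_t-f_{t-1}|$ is the mean of $\sum_y|q_u^H(y)-\bar q^H(y)|$, where $|H|=n-t+1$. This is at most $2J_{n-t+1}$, by \eqref{eq:N}. Now sum the bounds of Proposition~\ref{prop:key}.
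\end{proof}

\section{Conclusion}

\subsection*{Remarks and open questions}

We have made no attempt to optimize the constants. It would be interesting to know the best constant in Theorem~\ref{thm:cheeger}, which is at most $2/3$. For very small sets, Theorem~\ref{thm:profile} loses a constant factor in $\log(1/\mu)$, and we do not know whether this is necessary.

\begin{question}
In Theorem~\ref{thm:profile}, can one always take $\mu(\cB)\le\mu(\cA)$?
\end{question}

Our argument needs an energy which is a sum of powers of distances. So it does not apply as it stands to the modified log-Sobolev inequality, or to shuffles which permute larger blocks of positions.

\begin{question}
Are the modified log-Sobolev constants of $G$ and $\Gamma$ equal up to an absolute constant factor?
\end{question}

A positive answer would be a further step towards showing that the interchange process mixes about as fast as $n$ independent particles; see \cite{Oliveira,HS} for this problem.

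Finally, for the complete graph, \cite{EFF2} and \cite{Filmus} show that a balanced set whose boundary is almost least possible is close to a dictatorship. For a general graph, Corollary~\ref{cor:stable} gives only noise stability, and it is natural to ask for a precise description of such sets.

\end{document}
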